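\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[1]{\langle #1\rangle}
\newcommand{\V}{\mathbf V}
\newcommand{\bc}{\mathbf c}
\newcommand{\T}{\mathcal T}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\F}{\mathcal F}
\newcommand{\Ch}{\mathsf C}
\newcommand{\n}{\mathsf n}
\newcommand{\rk}{\mathsf r}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Boundary Toda theories and quantum symmetric pairs]{Ward identities and null vectors for boundary Toda Conformal Field Theories from quantum symmetric pairs}
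\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which exponential boundary interactions preserve the $W$-algebra of a Toda Conformal Field Theory, for every simple Lie algebra and every small enough coupling constant. The boundary cosmological constants are allowed to be matrices. In the probabilistic construction of the theory, the Ward identities hold if and only if these matrices represent the coideal subalgebra of the split quantum symmetric pair. The coefficient of the level two higher equation of motion of boundary Liouville theory turns out to be a defining relation of this algebra.

We also prove that the null vectors of fully degenerate boundary fields decouple, at any level, when the cosmological constants on their two sides satisfy relations of the same form.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

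\subsection{The setting: boundary Toda theory}

\subsubsection{Toda Conformal Field Theories}
Let $\g$ be a complex simple Lie algebra, whose simple roots $e_1,\dots,e_\rk$ span a Euclidean space $\mathfrak a$. The Toda Conformal Field Theory (CFT) on the upper half-plane $\HH$ describes a random map $\Phi:\HH\to\mathfrak a$. Up to curvature terms its action is
\begin{equation}\label{eq:action}
\frac1{4\pi}\int_\HH|\nabla\Phi|^2+\sum_i\mu_i\int_\HH e^{\gamma\ps{e_i,\Phi}}+\sum_iB_i\int_\R e^{\frac\gamma2\ps{e_i,\Phi}}.
\end{equation}
Here $\gamma>0$ is the coupling constant, and the $\mu_i>0$ are the bulk cosmological constants. Liouville theory is the case $\g=\mathfrak{sl}_2$. The boundary cosmological constants $B_i$ are usually numbers. They may also be matrices acting on an auxiliary (Chan--Paton) space, and then the exponential of the boundary term is ordered along $\R$.

\subsubsection{Higher-spin symmetry and boundary conditions}
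The known exact formulas for Toda theories rest on a family of holomorphic currents, which form the $W$-algebra $\mathcal W(\g)$. A boundary condition preserves this symmetry if each current agrees with its antiholomorphic counterpart on $\R$. Correlation functions containing a current are then rational in its position, and this is the content of the \emph{Ward identities}. Combined with the vanishing of the \emph{null vectors} of degenerate fields, they are the source of the Belavin--Polyakov--Zamolodchikov (BPZ) equations.

In Liouville theory every value of $B_1$ preserves the symmetry. In higher rank, work in physics on the related affine Toda models suggests otherwise. Classical integrability allows only special scalars $B_i$ \cite{BCDR}, and quantum versions of these values are studied in \cite{Fat}. Baseilhac and Belliard \cite{BB} argued, from the algebra of non-local charges, that operator-valued couplings should satisfy the generalized $q$-Onsager relations. For the conformal theories, Fateev and Ribault \cite{FR} studied symmetric boundary conditions by classical and bootstrap methods.

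\subsection{Probabilistic approaches to boundary Liouville and Toda theories}
The path integral was constructed for Liouville theory in \cite{DKRV,HRV}, and for Toda theories in \cite{CRV,CH0}. The structure constants of boundary Liouville theory were computed in \cite{ARS,ARSZ}, and its conformal bootstrap is the subject of \cite{GRW}.

\subsubsection{Ward identities and higher equations of motion}
The boundary BPZ equations of Liouville theory were first proved by Ang \cite{Ang}. Cercl\'e \cite{Cer} derived them from the Ward identities, together with the level two higher equations of motion predicted in \cite{BeBe}; see also \cite{BaWu}. He found that, for $\gamma<\sqrt2$, the null vector of $V_{-\gamma/2}$ is proportional to
\begin{equation}\label{eq:HEM}
\mu_L^2+\mu_R^2-2\mu_L\mu_R\cos\tfrac{\pi\gamma^2}4-\mu\sin\tfrac{\pi\gamma^2}4,
\end{equation}
where $\mu_L,\mu_R$ are the boundary constants on the two sides of the field. That paper proposes two further problems: degenerate fields of higher level, and boundary Toda theories.

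For $\g=\mathfrak{sl}_3$, Ward identities on the sphere were proved in \cite{CHu}. The boundary case with scalar $B_i$ is treated in \cite{CH1,CH2} by explicit computation with the spin three current. For general $\g$, Ward identities for Dotsenko--Fateev integrals are obtained in \cite{CerW}.

\subsubsection{Contribution of the present paper}
We address both problems for all $\g$, without using any formula for the currents.
\begin{enumerate}
\item We prove the Ward identities when the matrices $B_i$ satisfy the relations of a quantum symmetric pair coideal subalgebra.
\item We prove that these relations are necessary. In particular we classify the scalar boundary conditions in every type.
\item We prove that the null vectors of fully degenerate boundary fields decouple under explicit conditions that generalize the vanishing of \eqref{eq:HEM}.
\end{enumerate}
These are statements about the path integral itself, for arbitrary $\mu_i>0$. Their main limitation is that $\gamma$ must lie below a threshold depending on $\g$ and on the spins and degenerate weights involved. We do not reach the whole subcritical range.

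\subsection{Method of proof and main results}

\subsubsection{Definition of the correlation functions}
We set
\[
\kappa_{ij}=\tfrac{\gamma^2}2\ps{e_i,e_j},\qquad \theta_i=\tfrac\pi2\kappa_{ii},\qquad m_{ij}=-\frac{2\ps{e_i,e_j}}{|e_i|^2}\quad(i\ne j),
\]
and define the background charge $Q\in\mathfrak a$ by $\ps{Q,e_i}=\frac\gamma2|e_i|^2+\frac2\gamma$.

We insert Vertex Operators with weights $\alpha_k\in\mathfrak a$ at points $z_1,\dots,z_N\in\HH$, and with weights $\beta_l\in\mathfrak a$ at real points $s_1<\dots<s_M$. Their product is denoted by $\V$. As in \cite{Cer}, we extend the list $(z_k,\alpha_k)$ to $1\le k\le 2N+M$ by appending the $(\bar z_k,\alpha_k)$ and the $(s_l,\beta_l)$.

The $s_l$ cut $\R$ into arcs $I_0,\dots,I_M$. The arc $I_l$ carries operators $B_i^{(l)}$ on a finite-dimensional Hermitian space $\mathsf E_l$, and $s_l$ carries a linear map $\Psi_l:\mathsf E_l\to\mathsf E_{l-1}$. For a functional $O$ of $\Phi$, the matrix-valued correlation function $\ps{O\,\V}$ is defined in Section~\ref{sec:def}. We always assume the condition (H) stated there, which consists of the Seiberg bounds and an integrability condition. The latter is automatic when $B_i+B_i^*\ge0$.

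\subsubsection{The currents}
Let $W[\varphi]$ be a polynomial in the components of $\partial\varphi,\partial^2\varphi,\dots$, for $\varphi$ with values in $\mathfrak a_\C$. It has \emph{spin} $\Delta$ if each monomial contains $\Delta$ derivatives. We call it a \emph{current} if, for every $i$ and every holomorphic germ $\psi$ at $z$,
\begin{equation}\label{eq:screen}
\Res_{t=z}\ e^{\gamma\ps{e_i,\psi(t)}}\,W\big[\psi-\tfrac\gamma2e_i\log(\cdot-t)\big](z)\,dt=0.
\end{equation}
This is the Feigin--Frenkel description of $\mathcal W(\g)$ as the joint kernel of the screening operators. The stress-energy tensor $\ps{Q,\partial^2\varphi}-\ps{\partial\varphi,\partial\varphi}$ is an example. We put $w(\alpha)=W[-\frac\alpha2\log](1)$. We use the following known fact \cite{FF,Ara,ACL}.
\begin{itemize}
\item[(W)] There are currents $W_1,\dots,W_\rk$, whose spins are the degrees of $\g$, such that $w_1,\dots,w_\rk$ generate the polynomials in $\alpha$ that are invariant under $\alpha\mapsto Q+\sigma(\alpha-Q)$ for all $\sigma$ in the Weyl group.
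\end{itemize}

Extend the field by $\Phi(\bar x)=\Phi(x)$. Let $\eta_\eps$ be a smooth radial mollifier supported in $B(0,\eps)$, and set
\[
W_\eps(z)=W[\Phi*\eta_\eps](z),\qquad \ps{W(z)\,O\,\V}=\lim_{\eps\to0}\ps{W_\eps(z)\,O\,\V}\qquad(z\notin\R),
\]
with $\partial=\partial_z$. No counterterm is subtracted. For $\im z<0$ this is the antiholomorphic current at $\bar z$. The symmetry is therefore preserved exactly when this function is holomorphic across $\R$.

\subsubsection{Ward identities}
For an integer $m\ge0$ define
\begin{equation}\label{eq:P}
P_{i,m}(x,y)=(x-y)^{\mathbf 1_{m\text{ even}}}\prod_{\substack{0<k\le m\\ k\equiv m\ (2)}}\Big(x^2+y^2-2xy\cos k\theta_i-\mu_i\frac{\sin^2k\theta_i}{\sin\theta_i}\Big).
\end{equation}
We write $P(B,B')\cdot\Psi$ for the result of replacing each monomial $x^ay^b$ of $P$ by $B^a\Psi B'^b$. The relations that govern the problem are
\begin{equation}\label{eq:serre}
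P_{i,m_{ij}}(B_i,B_i)\cdot B_j=0\qquad\text{for all }i\ne j.
\end{equation}
For $m_{ij}=0$ they say that $B_i$ and $B_j$ commute. For $m_{ij}=1$ the polynomial is exactly \eqref{eq:HEM}, and the relation reads
\[
B_i^2B_j-2\cos\theta_i\,B_iB_jB_i+B_jB_i^2=\mu_i\sin\theta_i\,B_j .
\]
These are the defining relations of the coideal subalgebra of the split quantum symmetric pair, or split $\imath$quantum group, at $q_i=e^{\ii\theta_i}$ \cite{Let,Kolb}. This algebra deforms the enveloping algebra of the fixed points of the Chevalley involution, for example $\mathfrak{so}_n\subset\mathfrak{sl}_n$.

We say that $O$ is \emph{away from} an open set $\Omega\subset\C$ if it is a bounded function of the field outside the closure of $\Omega$. The sets $\Omega$ are always symmetric under conjugation.

\begin{theorem}\label{thm:ward}
For every $\g$ and $\Delta\ge2$ there is $\gamma_0>0$ such that the following holds for $\gamma<\gamma_0$. Let $W$ be a current of spin $\Delta$, let $\Omega$ contain no insertion, and let $O$ be away from $\Omega$.
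\begin{enumerate}
\item The limit $\ps{W(z)\,O\,\V}$ exists and is holomorphic in $\Omega\setminus\R$.
\item If the $B_i^{(l)}$ satisfy \eqref{eq:serre}, it extends holomorphically across $\Omega\cap I_l$.
\item If \eqref{eq:serre} holds on every arc, then
\begin{equation}\label{eq:ward}
\ps{W(z)\V}=\sum_{k=1}^{2N+M}\bigg(\frac{w(\alpha_k)\ps\V}{(z-z_k)^\Delta}+\sum_{n=1}^{\Delta-1}\frac{\ps{W^{(k)}_{-n}\V}}{(z-z_k)^{\Delta-n}}\bigg)
\end{equation}
for coefficients $\ps{W_{-n}^{(k)}\V}$, the descendants, that do not depend on $z$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:converse}
Let $\gamma<\gamma_0(\g)$ and let the $\Psi_l$ be invertible. Suppose that \eqref{eq:serre} fails on $I_l$. Then there are a disk $\Omega$ centered on $I_l$ and containing no insertion, an observable $O$ away from $\Omega$, and a generator $W_j$, such that $\ps{W_j(z)\,O\,\V}$ has no holomorphic extension to $\Omega$.
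\end{theorem}

For $\mathfrak{sl}_3$, Ward identities are stated in \cite{CH1} for all scalars with $\re B_i\ge0$, in terms of descendants defined by subtracting remainder terms. By Theorem~\ref{thm:converse}, the current itself is conserved only for the special values listed in Corollary~\ref{cor:scalar}. The obstruction comes from the collision of three boundary screening operators.

\subsubsection{Degenerate fields}
A weight $\beta$ is \emph{fully degenerate} if there are integers $m_i,n_i\ge0$ with
\begin{equation}\label{eq:deg}
\tfrac\gamma2\ps{\beta,e_i}=-\tfrac12m_i\kappa_{ii}-n_i\qquad(1\le i\le\rk).
\end{equation}
For $\mathfrak{sl}_2$ this is the whole Kac table. A \emph{null relation of order $\Delta$} for $\beta$ is a finite family of currents $W^a$ of spin at most $\Delta$, and of integers $k_a\ge-\Delta$, such that
\begin{equation}\label{eq:null}
\sum_a\Res_{z=0}z^{k_a}\,W^a\big[\psi-\tfrac\beta2\log\big](z)=0\qquad\text{for every germ }\psi\text{ at }0 .
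\end{equation}
In other words, this combination of modes kills the highest weight vector of the Fock module.

For irrational $\gamma^2|e_1|^2$, every null vector gives such a relation. Indeed, every vector of the Verma module is a combination of single modes of (composite) currents applied to the highest weight vector \cite[\S4.5]{LL}, and the image of the Verma module in the Fock module is irreducible \cite{AF}.

\begin{theorem}\label{thm:null}
Fix $\g$, $\Delta$ and $(m_i)$, and let $\gamma$ be small enough. Assume that \eqref{eq:serre} holds on every arc, that $\beta_l$ satisfies \eqref{eq:deg}, and that
\begin{equation}\label{eq:fusion}
P_{i,m_i}\big(B_i^{(l-1)},(-1)^{n_i}B_i^{(l)}\big)\cdot\Psi_l=0\qquad(1\le i\le\rk).
\end{equation}
Then every null relation of order $\Delta$ for $\beta_l$ holds within correlation functions:
\[
\sum_a\Res_{z=s_l}(z-s_l)^{k_a}\ps{W^a(z)\V}=0 .
\]
\end{theorem}

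For $\mathfrak{sl}_2$ and $(m,n)=(1,0)$, condition \eqref{eq:fusion} is the vanishing of \eqref{eq:HEM}. For $(m,n)=(0,1)$ it is $\mu_L+\mu_R=0$. These are the two conditions of \cite{Ang,Cer}.

\subsubsection{Outline of the proofs}
We expand the interaction to a high finite order in a small neighborhood of the current, and keep it intact elsewhere. The terms of the expansion are Coulomb gas integrals. If they are holomorphic across $\R$, then so is the correlation function, because it is close to them at every small scale (Section~\ref{sec:ward}).

To study these integrals (Section~\ref{sec:coulomb}), we rotate each bulk point and its mirror image onto $\R$. This manipulation comes from string theory \cite{KLT,Sti}; we justify it in the presence of the non-integrable poles created by the current. Each bulk point becomes a chord joining two boundary points. The sum over chords is a $q$-deformed Wick rule, which turns the quantum Serre relations into \eqref{eq:serre}. Algebraically, this is the star product description of quantum symmetric pairs \cite{KY,CKY}. The classical link between quantum Serre relations and screening contours \cite{BMP,SV,FF} then allows the current to cross $\R$.

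\subsection{Some perspectives}
We expect the same algebra to govern the whole subcritical range. Our proof needs many moments of multiplicative chaos, so a new idea is required there. We also insert one current at a time, and we do not identify Virasoro descendants with derivatives in the insertion points, as is done for Liouville theory in \cite{Cer}. Finally, the boundary conditions of \cite{CH0} that are twisted by a diagram automorphism should correspond to quasi-split quantum symmetric pairs.

\section{Probabilistic definition of the correlation functions}\label{sec:def}

\subsection{The probabilistic setting}
Let $X$ be the centered $\mathfrak a$-valued Gaussian field with $\E[\ps{u,X(x)}\ps{v,X(y)}]=\ps{u,v}G(x,y)$, where
\[
G(x,y)=-\ln|x-y|-\ln|x-\bar y|+2\ln|x|_++2\ln|y|_+,\qquad |x|_+=\max(1,|x|).
\]
For $\bc\in\mathfrak a$ we put $\Phi=X+H+\bc$, with
\[
H=-2Q\ln|\cdot|_++\sum_{k=1}^N\alpha_kG(\cdot,z_k)+\sum_{l=1}^M\tfrac{\beta_l}2G(\cdot,s_l).
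\]
Let $\Phi^\eps$ denote circle averages in $\HH$ and semicircle averages on $\R$. The Gaussian multiplicative chaos measures are
\[
A_i=\lim_{\eps\to0}\eps^{\kappa_{ii}}e^{\gamma\ps{e_i,\Phi^\eps(x)}}d^2x\quad\text{on }\HH,\qquad
L_i=\lim_{\eps\to0}\eps^{\kappa_{ii}/2}e^{\frac\gamma2\ps{e_i,\Phi^\eps(y)}}dy\quad\text{on }\R .
\]
Their masses on open sets have all negative moments \cite{RV,HRV}. For an interval $I$ contained in an arc, the ordered exponential is
\[
\mathcal P(I)=\sum_{n\ge0}(-1)^n\sum_{i_1,\dots,i_n}B_{i_1}\cdots B_{i_n}\int_{y_1<\dots<y_n\text{ in }I}L_{i_1}(dy_1)\cdots L_{i_n}(dy_n).
\]
Let $\mathbf s=\sum_{k\le N}\alpha_k+\frac12\sum_l\beta_l-Q$. Omitting the usual explicit prefactor, we define
\[
\T=e^{-\sum_i\mu_iA_i(\HH)}\,\mathcal P(I_0)\Psi_1\mathcal P(I_1)\cdots\Psi_M\mathcal P(I_M),\qquad
\ps{O\,\V}=\int_{\mathfrak a}e^{\ps{\mathbf s,\bc}}\,\E[O(\Phi)\,\T]\,d\bc .
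\]
For scalar $B_i$ this is the definition of \cite{CH0,CH1}.

\subsection{Existence of the correlation functions}
Choose $b_i\ge0$ such that $B_i+B_i^*\ge-2b_i$ on every arc. Gr\"onwall's lemma gives $\|\mathcal P(I)\|\le e^{\sum_ib_iL_i(I)}$. Hence
\begin{equation}\label{eq:Z}
\|\T\|\le C\,Z\,e^{-\frac12\sum_i\mu_iA_i(\HH)},\qquad Z=\exp\sum_i\frac{b_i^2L_i(\R)^2}{2\mu_iA_i(\HH)},
\end{equation}
and $Z$ does not depend on $\bc$. Our standing assumption is the following.
\begin{itemize}
\item[(H)] We have $\ps{\alpha_k-Q,e_i}<0$ for all $i$ and $k\le2N+M$, the coordinates of $\mathbf s$ in the basis $(e_i)$ are positive, and $\E[Z^2]<\infty$.
\end{itemize}
For a ball $E_1\subset\HH$ set $\Lambda(\bc)=\|e^{-\frac14\sum_i\mu_iA_i(E_1)}\|_{L^{12}}\le1$. The negative moments give $\Lambda(\bc)\le C_k\prod_i\min(1,e^{-k\ps{e_i,\bc}})$ for every $k$, so
\begin{equation}\label{eq:Lambda}
\int_{\mathfrak a}e^{\ps{\mathbf s,\bc}}\Lambda(\bc)\,d\bc<\infty .
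\end{equation}
In particular $\ps{O\,\V}$ converges absolutely for bounded $O$.

\begin{lemma}\label{lem:int}
Under the Seiberg bounds, $\E[Z^2]<\infty$ in each of the following cases:
\begin{enumerate}
\item all $b_i$ vanish;
\item all $\beta_l$ vanish, and $\ps{\alpha_k,e_i}>\frac\gamma2|e_i|^2$ and $4\rk\,b_i^2\sin\theta_i<\mu_i$ for all $i$ and $k\le N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only the second case needs proof. By H\"older's inequality, it suffices to show that $R_i=L_i(\R)^2/A_i(\HH)$ satisfies $\E[e^{aR_i}]<\infty$ for $a<1/(4\sin\theta_i)$.

The field $\ps{e_i,\Phi}/|e_i|$ is a Liouville field with coupling $\gamma|e_i|$. Suppose first that $z_1$ is the only insertion. Weight the law by the power of $L_i(\R)$ that corresponds to fixing the boundary length. Then \cite[Theorem 1.2]{ARS} states that $R_i/(4\sin\theta_i)$ has a Gamma law with unit scale. H\"older's inequality and the negative moments of $L_i(\R)$ remove the weight.

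Each further insertion adds a positive multiple of $G(\cdot,z_k)$ to the field. Truncating this function above its supremum on $\R$ can only increase $R_i$. The truncated function has finite Dirichlet energy, so it changes the law of $R_i$ by a density that has all moments. We conclude by H\"older's inequality again.
\end{proof}

\subsection{Some technical estimates}
From now on we fix $\Delta$ and set
\[
\n=4(\Delta+1)(2\Delta^2+1).
\]
We only use integrals with at most $\n$ points and $L^p$ norms with $p$ bounded in terms of $\n$. We take $\gamma$ so small that they converge. Constants $C$ may depend on the data of the correlation function, but not on $\bc$.

\subsubsection{Windows}
Up to a constant factor, the law of $\Phi$ under $e^{\ps{\mathbf s,\bc}}d\bc\otimes\mathbb P$ is covariant under dilations \cite{HRV,CH0}. Near any given point we may therefore assume that we are away from the unit circle.

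A \emph{window} is a compact set $K\subset\overline\HH$ that avoids the insertions and the unit circle. It comes with two disjoint balls $E_0,E_1\subset\HH$ that avoid $K$ and the insertions.

We also use the families of windows $\{\ell/2\le|x-x_0|\le2\ell\}$, where either $x_0$ is an insertion and $\ell\to0$, or $x_0=0$ and $\ell\to\infty$. For such a family, lengths and derivatives are measured in units of $\ell$. The ball $E_0$ is dilated with the window and $E_1$ stays fixed. Modulo constants, the rescaled field on $K\cup E_0$ is a free field plus a function that is bounded with all its derivatives. All the estimates below are therefore uniform in $\ell$.

The letter $U$ denotes either a disk with closure in $\HH$ or a half-disk centered on $\R$. Its radius is $r\le1$. We let $\Omega$ be the union of $U$, its mirror image and, for a half-disk, the open diameter. We put $d(z)=\operatorname{dist}(z,\R\cup\partial\Omega)$. The $\sigma$-algebra generated by $X$ outside the closure of $U$ is $\F_U$.

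Let $U\subset K$, and set
\[
\mathsf a=1+\sum_iA_i(E_0),\qquad \mathsf m=\sum_i\big(A_i(U)^{1/2}+L_i(\Omega\cap\R)\big).
\]
For $z\in U$ and $\eps\le d(z)/4$ we have
\begin{equation}\label{eq:mom}
\|\mathsf m/\mathsf a\|_p\le Cr^{1/2},\qquad \|A_i(B(z,\eps))/\mathsf a\|_p\le C\eps,\qquad \|W_\eps(z)\|_p\le C\eps^{-\Delta}.
\end{equation}
Indeed, $A_i/A_i(E_0)$ and $L_i/A_i(E_0)^{1/2}$ depend on the field only modulo constants. The integer moments of chaos are explicit integrals, which give the exponents $2-O(\gamma^2p)$ for areas and $1-O(\gamma^2p)$ for lengths. The last bound holds because $W_\eps(z)$ is a polynomial in Gaussian variables.

\subsubsection{Angular averages}
A current creates non-integrable poles, whose contribution is finite because of cancellations between angles. The next lemma quantifies this. Indices $a,b$ label points, each point has a color $i_a$, and we write $e_a=e_{i_a}$ and $\kappa_{ab}=\kappa_{i_ai_b}$.

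\begin{lemma}\label{lem:ang}
Let $D\subset\C$ contain the unit disk, let $n\le\n$, and let $\rho=e^{g}\prod_{a<b}|x_a-x_b|^{-2\kappa_{ab}}$ on $D^n$. Assume the following for every set $S$ of indices, when the variables outside $S$ are fixed. The functions $f$ and $g$ extend holomorphically in $(x_a,\bar x_a)_{a\in S}$ to the polydisk of radius $\frac12$, on which $|f|\le K_1$ and $g$ varies by at most $K_2$.

Let $k_a\ge0$ satisfy $\sum_ak_a\le\Delta$, and let $\chi$ be a function of $|x_1|,\dots,|x_n|$. Whenever the left side converges absolutely,
\[
\Big|\int_{D^n}\chi\,f\,\rho\prod_ax_a^{-k_a}\Big|\le CK_1e^{K_2}\int_{D^n}|\chi\rho| .
\]
\end{lemma}
\begin{proof}
We may restrict to $|x_1|<\dots<|x_n|$. Put $r_j=\min(|x_j|,\frac12)$ and $r_{n+1}=\frac12$. Call $j$ a gap if $R_j:=r_{j+1}/(2r_j)>1$. For each gap $j$ substitute
\[
(x_a,\bar x_a)\mapsto(\omega_jx_a,\omega_j^{-1}\bar x_a)\qquad\text{for all }a\le j.
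\]
When $|\omega_j|=1$ this preserves the measure, the set of gaps and $\chi$. So we may average the integrand over these $\omega_j$.

Now let $1\le|\omega_j|\le R_j$. The substituted variables stay in the disk of radius $\frac14$. If no gap separates $a$ from $b$, then $(x_a-x_b)(\bar x_a-\bar x_b)$ is unchanged. If a gap separates $a<b$, their factor is $(x_b\bar x_b)^{-\kappa_{ab}}(1-x_a/x_b)^{-\kappa_{ab}}(1-\bar x_a/\bar x_b)^{-\kappa_{ab}}$, and both ratios have modulus at most $\frac12$. Hence the integrand is holomorphic in the $\omega_j$, and $|\rho|$ changes by a factor of at most $Ce^{K_2}$.

We can therefore move the average to $|\omega_j|=R_j$. There every $|x_a|$ is at least $2^{-n-1}$, so $\prod_ax_a^{-k_a}$ is bounded.
\end{proof}

Let $\T_U=e^{-\sum_i\mu_iA_i(U)}\mathcal P(\Omega\cap\R)$. Give $L_i$ the degree $e_i$ and $A_i$ the degree $2e_i$, and expand $\T_U=\sum_\nu T_\nu$ by degree. For $\nu=\sum_i\nu_ie_i$ we write $|\nu|=\sum_i\nu_i$.

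\begin{lemma}\label{lem:cond}
Let $|\nu|\le\n$ and $z\in\Omega\setminus\R$. As $\eps\to0$, the variable $f_{\nu,\eps}(z)=\E[W_\eps(z)T_\nu\,|\,\F_U]$ has a limit $f_\nu(z)$. For $\eps\le d(z)/4$,
\[
\|\mathsf a^{-\n}f_\nu(z)\|_p\le Cd(z)^{-\Delta},\qquad \|\mathsf a^{-\n}(f_{\nu,\eps}-f_\nu)(z)\|_p\le Cd(z)^{-\Delta}\eps .
\]
\end{lemma}
\begin{proof}
By symmetry take $z\in U$. Let $D=B(z,d(z))$ and condition first on $\F_D$. In $D$ the field is a Dirichlet free field plus a harmonic function $h$. The term $T_\nu$ is a sum of products $T'\prod_aA_{i_a}(D)$, where $T'$ is $\F_D$-measurable.

By rotation invariance, the derivatives $\partial^k$ at $z$ of the mollified Dirichlet field have zero contraction with each other. Girsanov's theorem then gives
\[
\E\Big[W_\eps(z)\prod_aA_{i_a}(D)\,\Big|\,\F_D\Big]=\int_{D^n}\rho(x)\,W\Big[\Big(h+\gamma\sum_ae_aG_D(\cdot,x_a)\Big)*\eta_\eps\Big](z)\,dx,
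\]
where $G_D$ is the Green function and $\rho$ is the conditional joint intensity of the $A_{i_a}$.

The $k$-th derivative at $z$ of the mollification of $\ln|\cdot-x|$ is $(x-z)^{-k}$ times a bounded function of $|x-z|/\eps$. This function is constant for $|x-z|\ge\eps$. After rescaling $D$ to the unit disk, Lemma~\ref{lem:ang} applies to each monomial, with $K_1e^{K_2}\le Cd(z)^{-\Delta}e^{C\omega}$. Here $\omega$ is the oscillation of $h$ on $B(z,\frac34d(z))$, which has uniform Gaussian tails.

Thus $\E[W_\eps(z)T_\nu|\F_D]$ is bounded by $Cd(z)^{-\Delta}e^{C\omega}\,\E[\mathsf m^{|\nu|}|\F_D]$. For the difference between two scales $\eps'<\eps$, the radial functions vanish unless some $x_a$ lies in $B(z,\eps)$. One factor $\mathsf m^2$ is then replaced by $\sum_iA_i(B(z,\eps))$. We conclude by \eqref{eq:mom} and H\"older's inequality, since $\mathsf a$ is $\F_U$-measurable.
\end{proof}

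\section{Ward identities for Coulomb gas integrals}\label{sec:coulomb}
This section is deterministic.

\subsection{The integrals}
A \emph{configuration} in $U$ is a finite set of colored points of $U$ (bulk points) and of $\Omega\cap\R$ (boundary points). Let $t=(t_a)$ list the bulk points, their conjugates and the boundary points. The degree of the configuration is $\sum_ae_a$. Reading the colors of the boundary points from left to right gives a word $\mathsf w$ in letters $x_1,\dots,x_\rk$.

A \emph{background} is a holomorphic map $\psi$ from a neighborhood of $\overline\Omega$ to $\mathfrak a_\C$ with $\psi(\bar z)=\overline{\psi(z)}$. Put
\[
\rho_\psi(t)=\prod_{a<b}|t_a-t_b|^{-\kappa_{ab}}\prod_ae^{\gamma\ps{e_a,\psi(t_a)}},\qquad \psi_t=\psi-\frac\gamma2\sum_ae_a\log(\cdot-t_a).
\]
Let $\pi$ be a linear map from the free algebra on the $x_i$ to a space of matrices. We define
\[
\I^U_\nu[\pi,\psi](z)=\int\prod_{\text{bulk points}}(-\mu_{i})\ \pi(\mathsf w)\,\rho_\psi(t)\,W[\psi_t](z),\qquad z\in\Omega\setminus\R .
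\]
The integral runs over configurations of degree $\nu$. It is a principal value: we impose $|t_a-z|>\eps$ and let $\eps\to0$. By Lemma~\ref{lem:ang} the limit exists, and mollifying the poles gives the same limit. The case of interest is the algebra morphism $\pi_B:x_i\mapsto-B_i$.

Let $\mathcal B_k$ be the Banach space of functions on $\Omega\setminus\R$ with $\sup d^k|f|<\infty$. Lemma~\ref{lem:ang} shows that
\begin{equation}\label{eq:Ibound}
\|\I_\nu^U[\pi,\psi]\|_{\mathcal B_\Delta}\le C\int\rho_\psi,
\end{equation}
where $C$ depends on $\psi$ only through $\sup d\,|\psi'|$. The lemma also allows complex $\psi$. So $\psi\mapsto\I^U_\nu[\pi,\psi]\in\mathcal B_\Delta$ is continuous for uniform convergence near $\overline\Omega$, and real analytic on finite-dimensional spaces of backgrounds.

We call $f\in\mathcal B_k$ \emph{regular} if it extends holomorphically to $\Omega$.

\begin{lemma}\label{lem:reg}
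On each compact subset of $\Omega$, a regular $f$ satisfies $|f|\le C\|f\|_{\mathcal B_k}$. Hence regular functions form a closed subspace of $\mathcal B_k$, which is stable under integration against a parameter when the norms are integrable.
\end{lemma}
\begin{proof}
Apply the maximum principle to $(z-u)^k(z-v)^kf(z)$ on disks in $\Omega$ with real diameter $[u,v]$.
\end{proof}

\subsubsection*{Frozen points}
We also integrate over all of $\HH$, for backgrounds $\psi=-\frac12\sum_k\sigma_k\log(\cdot-u_k)$ with $u_k\in\R$ and $\sigma_k\in\mathfrak a$. The factor $e^{\gamma\ps{e_a,\psi(t_a)}}$ then means $\prod_k|t_a-u_k|^{-\kappa_{ak}}$, where $\kappa_{ik}=\frac\gamma2\ps{\sigma_k,e_i}$. We call the $u_k$ \emph{frozen points}. The background is \emph{confining} if $\kappa_{ik}<\frac14$ and $\sum_k\kappa_{ik}>2\Delta+10$ for all $i,k$. In that case $\I^\HH_\nu[\pi,\psi]$ converges.

Separating the points outside $U$ from those inside gives
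\begin{equation}\label{eq:split}
\I^\HH_\nu[\pi,\psi]=\I^U_\nu[\pi,\psi]+\sum_{\nu'<\nu}\int\prod(-\mu_i)\,\rho_\psi(t')\ \I^U_{\nu'}\big[\pi(\mathsf w_-\cdot\mathsf w_+),\psi_{t'}\big].
\end{equation}
Here $t'$ runs over configurations of degree $\nu-\nu'$ outside $U$, and $\mathsf w_\pm$ are its words on the two sides of $U$. The quantity $\sup d\,|\psi_{t'}'|$ is bounded uniformly in $t'$. By \eqref{eq:Ibound}, the norms of the integrands are integrable.

\subsection{Chord diagrams and contours}
Put $q_{ab}=e^{\ii\pi\kappa_{ab}}$. Frozen points are recorded in words by additional letters, which $\pi$ ignores. Define skew derivations by
\[
\partial_i1=0,\qquad \partial_i(x_j\mathsf w)=\delta_{ij}\mathsf w+q_{ij}\,x_j\,\partial_i\mathsf w .
\]
Let $\mathsf L_i,\mathsf R_i$ denote left and right multiplication by $x_i$. The quantum Serre elements are
\[
S_{ij}=\prod_{n=0}^{m_{ij}}\big(\mathsf L_i-q_{ii}^nq_{ij}\mathsf R_i\big)x_j .
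\]
We use the quantum Gabber--Kac theorem \cite[\S33.1]{Lus}, which holds for every Cartan datum.
\begin{itemize}
\item[(GK)] In a given degree, the linear forms that vanish on the ideal generated by the $S_{ij}$ are spanned by the forms $\partial_{j_1}\cdots\partial_{j_p}$.
\end{itemize}
It is proved there for a generic parameter. In each degree it is an equality between the ranks of two matrices with Laurent polynomial entries, so it fails for at most finitely many values of the parameter. It therefore holds in all degrees $|\nu|\le\n$ when $\gamma>0$ is small.

A \emph{chord diagram} on a word is a set of disjoint pairs of equal non-frozen letters. Its weight is the product of the following factors:
\begin{itemize}
\item $\zeta_i=\frac\ii2\mu_ie^{\ii\theta_i}$ for each chord of color $i$;
\item $q_{ik}$ for each unpaired letter $x_k$ enclosed by a chord of color $i$;
\item $q_{ij}$ for each crossing pair, and $q_{ij}^2$ for each nested pair, of chords of colors $i,j$.
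\end{itemize}
Let $\Ch(\mathsf w)$ be the sum, over all diagrams on $\mathsf w$, of the weight times the word of unpaired letters. The following is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:alg}
We have $\Ch(S_{ij})=P_{i,m_{ij}}(x_i,x_i)\cdot x_j$. For words $\mathsf u,\mathsf v$, the element $\Ch(\mathsf uS_{ij}\mathsf v)$ is a combination of elements $\mathsf u'\Ch(S_{ij})\mathsf v'$, where $\mathsf u',\mathsf v'$ are subwords of $\mathsf u,\mathsf v$.
\end{proposition}

We call $\pi$ \emph{admissible in degree $\nu$} if $\pi(\mathsf u\Ch(S_{ij})\mathsf v)=0$ whenever $\mathsf uS_{ij}\mathsf v$ has degree at most $\nu$. So $\pi_B$ is admissible in all degrees exactly when \eqref{eq:serre} holds.

Let $I$ be a bounded interval, and let $\phi$ be an increasing M\"obius map from $(0,\infty)$ onto $I$. The \emph{arc of angle $\vartheta$} is $\phi(e^{\ii\vartheta}\R_+)$. We only use $|\vartheta|\le\frac1{10}$.

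\begin{lemma}\label{lem:cont}
Let points of $I$ be divided into groups $1,\dots,p$, each group being integrated over its own ordered simplex. Suppose that the integrand is the product of:
\begin{itemize}
\item the Coulomb factor $\prod_{a<b}|t_a-t_b|^{-\kappa_{ab}}$;
\item a phase $q_{ab}$ for each pair with $a$ in a lower group than $b$ and $t_a<t_b$;
\item a function that is holomorphic in the region swept by the arcs below, with integrable power singularities at the ends of $I$.
\end{itemize}
Then for $\vartheta_1<\dots<\vartheta_p$ the integral equals the contour integral with group $g$ on the arc of angle $\vartheta_g$, and with a holomorphic branch of $\prod(t_a-t_b)^{-\kappa_{ab}}$. One group may be a single fixed point, provided its angle is $0$.
\end{lemma}
\begin{proof}
Write the points of group $g$ as $\phi(\omega_gr_a)$ with $r_a>0$. For $a$ in a lower group than $b$, take the branch of $(t_a-t_b)^{-\kappa_{ab}}$ that is positive when $t_a>t_b$. The contour integral is holomorphic in the $\omega_g$ while their arguments stay ordered. It is invariant under positive dilations of each $\omega_g$, so it is constant.

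Let the arguments tend to $0$. If $t_a<t_b$ in the limit, then $\arg(t_a-t_b)\to-\pi$, which produces $q_{ab}$. Dominated convergence applies because $|e^{\ii\vartheta}r-e^{\ii\vartheta'}r'|\ge|r-r'|$.
\end{proof}

Suppose that the groups are single points of colors $j_1,\dots,j_p$. Removing the highest point first shows that the total phase attached to a word $\mathsf w$ is $\partial_{j_1}\cdots\partial_{j_p}\mathsf w$. In this case the arcs can be moved across the point $z$ one at a time, keeping their order, without changing the integral. Indeed, with the other variables fixed, the residue at $t_a=z$ vanishes by \eqref{eq:screen}.

\subsection{Removing the bulk points}
For a confining background define
\[
\J_\nu(z)=\sum_{\mathsf w}\pi(\Ch(\mathsf w))\int_{\mathsf w}\rho_\psi(t)\,W[\psi_t](z)\,dt .
\]
The sum runs over words of degree $\nu$ with the frozen letters inserted. The integral runs over \emph{real} points ordered according to $\mathsf w$. Clearly $\J_\nu$ is holomorphic in $\C\setminus\R$.

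\begin{proposition}\label{prop:chord}
For every $\pi$, we have $\I^\HH_\nu[\pi,\psi](z)=\J_\nu(z)$ whenever $z\notin\R$ and all frozen points are at distance more than $100|\im z|$ from $\re z$.
\end{proposition}
\begin{proof}
The weights of chord diagrams are invariant under reversal of words. Using a real affine map, possibly decreasing, we may therefore take $z=\ii$.

\emph{Step 1: rotation.} Write the points of a configuration as $\xi_a+\ii\eta_a$. Add the frozen points, and add two fixed points $\pm\ii$ whose exponent $\kappa$ with every moving point is $-\lambda$. For $\im\tau>0$ and $|\tau|<2$, put $t_a=\xi_a+\tau\eta_a$ and
\[
\mathcal G(\tau,\lambda)=\int\prod_{\text{bulk points}}\Big(-\mu_i\frac\tau\ii\Big)\pi(\mathsf w)\,W[\psi_t](\tau)\prod_{\{a,b\}}\big((\xi_a-\xi_b)^2-\tau^2(\eta_a-\eta_b)^2\big)^{-\kappa_{ab}/2}.
\]
The last product runs over pairs that contain a moving point, and uses principal powers.

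The two added points contribute a factor of modulus $\prod_a|t_a^2-\tau^2|^\lambda$. For real $\lambda\in(\Delta,\Delta+1)$ this absorbs the poles of $W[\psi_t](\tau)$. The map $\xi+\ii\eta\mapsto\xi+\tau\eta$ is bi-Lipschitz, so $\mathcal G$ converges absolutely and is holomorphic in $\tau$.

At $\tau=\ii$, Lemma~\ref{lem:ang} shows that the principal value $\mathcal G(\ii,\lambda)$ is holomorphic in the strip $-\frac14<\re\lambda<\Delta+1$. Its value at $\lambda=0$ is $\I^\HH_\nu[\pi,\psi](\ii)$.

\emph{Step 2: the real limit.} Keep $\lambda\in(\Delta,\Delta+1)$, and let $\tau$ approach the interval $(\frac12,2)$. Since $|\xi+\tau\eta|\ge|\xi+\eta\re\tau|$, the function $\mathcal G$ stays bounded and dominated convergence applies. A bulk point becomes a chord with ends $v=\xi-\tau\eta<u=\xi+\tau\eta$.

Write $\bar a$ for the mirror image of $a$. The quadratic form of the pair $\{a,b\}$ is $(t_a-t_b)(t_{\bar a}-t_{\bar b})$. When it is negative in the limit, its argument tends to $-\pi$ and we get the phase $e^{\ii\pi\kappa_{ab}/2}$. The moduli multiply to $\prod|t_a-t_b|^{-\kappa_{ab}}$. The phases are as follows.
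\begin{itemize}
\item The two ends of a chord give $e^{\ii\theta_i}$. Since $\frac\tau\ii\,d\xi\,d\eta=\frac1{2\ii}\,du\,dv$, the chord has total weight $\zeta_i$.
\item A chord and a real point $y$ give $q$ if $v<y<u$.
\item Two chords give one factor $q$ if $(u-u')(v-v')<0$, that is, if they are nested. They give another if $(u-v')(v-u')<0$, that is, if their intervals overlap.
\end{itemize}
These are the weights in the definition of $\Ch$. So for real $\tau$, $\mathcal G(\tau,\lambda)$ is the sum of chord integrals that defines $\J_\nu(\tau)$, with one additional fixed chord $(-\tau,\tau)$ of exponent $-\lambda$.

\emph{Step 3: contours.} Let $I=(-\tau,3\tau)$. Fix the points outside $I$, the chords among them, and the set of those that are paired into $I$. Divide the points of $I$ into groups, from lowest to highest:
\begin{enumerate}
\item each point whose partner lies to the right of $I$, by decreasing position of the partner;
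\item one group containing the unpaired points and the chords inside $I$;
\item the fixed point $\tau$;
\item each point whose partner lies to the left of $I$, by decreasing position of the partner.
\end{enumerate}
Up to a constant, the phases between different groups are those of Lemma~\ref{lem:cont}. Indeed, a chord arriving from the left at $u$ has a factor $q$ for each point of types (1)--(3) to the left of $u$. A chord leaving to the right from $v$ has a factor $q$ for each point of types (2)--(3) to the right of $v$. The fixed chord has a factor $q$ for each point of type (2) to the left of $\tau$. Finally, two chords leaving on the same side have an extra factor $q$ exactly when they are nested.

We may therefore put these groups on arcs, all of which avoid $\tau$. Write the points on the arcs as $\tau(1+2\zeta)$, with $\zeta$ on fixed arcs from $-1$ to $1$. Parametrize affinely the points of the segments $[-100,-\tau]$ and $[3\tau,100]$. Call the resulting expression $\mathcal H(\tau,\lambda)$.

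It makes sense for $\tau$ in a complex neighborhood of $\{e^{\ii\vartheta}:0\le\vartheta\le\frac\pi2\}$. Indeed, the directions of all segments and arcs stay in a sector of opening less than $\pi$, so all distances remain comparable to their values at $\tau=1$. No point comes near $\tau$. Hence $\mathcal H$ is holomorphic in $\tau$ on this neighborhood, and in $\lambda$ on the whole strip of Step 1.

\emph{Step 4: conclusion.} For $\lambda\in(\Delta,\Delta+1)$, the bounded holomorphic functions $\mathcal G$ and $\mathcal H$ have the same boundary values for real $\tau$ near $1$. Thus $\mathcal G(\ii,\lambda)=\mathcal H(\ii,\lambda)$, and this identity continues to $\lambda=0$.

At $\lambda=0$ and real $\tau$ the additional chord disappears. By \eqref{eq:screen}, the arcs of type (4) can then be moved below $\tau$. By Lemma~\ref{lem:cont}, the result is the boundary value $\J_\nu(\tau+\ii0)$. Hence $\mathcal H(\tau,0)=\J_\nu(\tau)$ for $\im\tau>0$, and we take $\tau=\ii$.
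\end{proof}

\subsection{Crossing the boundary}

\begin{theorem}\label{thm:coul}
Let $|\nu|\le\n$. Assume that $U$ is a disk, or that $U$ is a half-disk and $\pi$ is admissible in degree $\nu$. Then $\I_\nu^U[\pi,\psi]$ is regular for every background $\psi$.
\end{theorem}
\begin{proof}
After an affine map, $\Omega$ lies in the unit disk. First let $\psi$ be confining, with all $|u_k|>200$. Proposition~\ref{prop:chord} gives $\I^\HH_\nu=\J_\nu$ on $\Omega\setminus\R$. If $U$ is a disk, this function is regular.

If $U$ is a half-disk, let $I=(-100,100)$ and fix the points outside $I$, with words $\mathsf w_\pm$. The word $\mathsf w$ inside $I$ has coefficient $\pi(\Ch(\mathsf w_-\mathsf w\,\mathsf w_+))$. By Proposition~\ref{prop:alg} and admissibility, this linear function of $\mathsf w$ vanishes on the Serre ideal. By (GK) it is a combination of the forms $\partial_{j_1}\cdots\partial_{j_p}$.

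So Lemma~\ref{lem:cont} applies with one point in each group. For $\im z>0$ we put all arcs below $\R$, and for $\im z<0$ we put them all above. Both expressions are holomorphic near $\Omega\cap\R$. They agree there, because the arcs can be moved across $z$ one at a time. Hence $\I^\HH_\nu$ is regular in this case too.

We now argue by induction on $|\nu|$. In \eqref{eq:split} the maps $\pi(\mathsf w_-\cdot\mathsf w_+)$ inherit admissibility in degree $\nu'$. The terms with $\nu'<\nu$ are thus regular, by induction and Lemma~\ref{lem:reg}. So $\I^U_\nu[\pi,\psi]$ is regular for the confining backgrounds above.

When there are enough frozen points, the confining weights $(\sigma_k)$ form a nonempty open set. By analyticity, regularity then holds for all real weights. Adding a constant to $\psi$ only multiplies the integral by a constant. Finally, the closed real span of $1$ and the functions $\log(1-z/u)$, $u>200$, contains all real polynomials. By Runge's theorem our backgrounds are dense, and we conclude with Lemma~\ref{lem:reg}.
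\end{proof}

\begin{proposition}\label{prop:conv}
Let $U$ be a half-disk, let $m=m_{ij}$ and let $\nu=(m+1)e_i+e_j$. If $\I^U_\nu[\pi,\psi]$ is regular for all $\psi$ and for each of $W_1,\dots,W_\rk$, then $\pi(\Ch(S_{ij}))=0$.
\end{proposition}
\begin{proof}
Let $\delta$ be the linear form giving the coefficient of $x_i^{m+1}x_j$, so that $\delta(\Ch(S_{ij}))=1$. Up to sign, $S_{ij}$ is the only Serre element of degree at most $\nu$. Hence $\pi-\pi(\Ch(S_{ij}))\,\delta$ is admissible in degree $\nu$, and every linear map is admissible in degrees $\nu'<\nu$.

Suppose that $\pi(\Ch(S_{ij}))\neq0$. By Theorem~\ref{thm:coul}, $\I^U_\nu[\delta,\psi]$ is then regular for all $\psi$. By affine invariance we may take $\Omega=B(1,\frac12)$.

Take $\psi=-\frac\alpha2\log$, where
\begin{equation}\label{eq:hyp}
\tfrac\gamma2\ps{\alpha,\nu}=m+2,\qquad -1<\tfrac\gamma2\ps{\alpha,e_i}<0 .
\end{equation}
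Let $W$ be one of the generators, with spin $\Delta'$. Give $t_1,\dots,t_{m+1}$ the color $i$ and $t_{m+2}$ the color $j$, and put
\[
K_\eps(z)=z^{\Delta'}\int_{\eps<t_1<\dots<t_{m+2}<1/\eps}\rho_\psi(t)\,W[\psi_t](z)\,dt .
\]
Splitting as in \eqref{eq:split} shows that $K_\eps$ is regular in $\Omega$. It is therefore holomorphic near the whole unit circle, and $\oint_{|z|=1}K_\eps'\,dz=0$.

Since $\kappa_{ij}=-\frac m2\kappa_{ii}$, we have $\sum_{a<b}\kappa_{ab}=0$. By \eqref{eq:hyp}, the measure $\rho_\psi\,dt$ is dilation invariant. Writing $t=r\hat t$ with $\hat t_{m+2}=1$, it equals $\frac{dr}r\,\varsigma(d\hat t)$ for a finite, positive, nonzero measure $\varsigma$.

Moreover $z^{\Delta'}W[\psi_t](z)=\Upsilon(t/z)$ for a rational function $\Upsilon$. It tends to $w(\alpha+\gamma\nu)$ when all arguments tend to $0$, and to $w(\alpha)$ when all tend to $\infty$. Integrating in $r$ gives, for $z\notin\R_+$,
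\[
zK'_\eps(z)=\int_{\hat t_1>\eps^2}\Big[\Upsilon\Big(\frac{\eps\hat t}{\hat t_1z}\Big)-\Upsilon\Big(\frac{\hat t}{\eps z}\Big)\Big]\varsigma(d\hat t)\ \xrightarrow[\eps\to0]{}\ \big(w(\alpha+\gamma\nu)-w(\alpha)\big)\int\varsigma .
\]
The left side is bounded in $\mathcal B_{\Delta'}$, hence uniformly bounded on the unit circle by Lemma~\ref{lem:reg}. Its average on the circle vanishes, so $w(\alpha+\gamma\nu)=w(\alpha)$.

The equality in \eqref{eq:hyp} is equivalent to $\ps{\alpha-Q,\nu}=-\frac\gamma2|\nu|^2$. Thus $\alpha+\gamma\nu-Q=s_\nu(\alpha-Q)$, where $s_\nu$ is the orthogonal reflection along $\nu$. By (W), $s_\nu(\alpha-Q)$ lies in the Weyl orbit of $\alpha-Q$. This holds on an open subset of an affine hyperplane that does not contain $0$. The Weyl group is finite, so one of its elements agrees with $s_\nu$ on a spanning set. Hence $s_\nu$ belongs to the Weyl group, and $\nu$ is proportional to a root.

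The coefficient of $e_j$ in $\nu$ is $1$, so $\nu$ would itself be a root. This is impossible, because the $e_i$-string through $e_j$ ends at $e_j+me_i$.
\end{proof}

\section{Rigorous derivation of the Ward identities}\label{sec:ward}

\subsection{Expansion in a small domain}
We first relate Lemma~\ref{lem:cond} to Coulomb gas integrals. Let $\varphi$ be a smooth $\mathfrak a$-valued function with compact support in $\HH$, away from the closure of $U$. Girsanov's theorem gives
\begin{equation}\label{eq:weak}
\E\big[e^{X(\varphi)}f_\nu(z)\big]=\E\big[e^{X(\varphi)}\big]\ \I^U_\nu[\pi_B,\psi](z),\qquad \psi(x)+\psi(\bar x)=(H+\bc+G\varphi)(x).
\end{equation}
This is for $U$ inside the unit disk. For $U$ outside it, the terms $\ln|\cdot|_+$ in $G$ add $\gamma\nu\ln|x|$ to the last expression.

The exponentials $e^{X(\varphi)}$ span a dense subspace of $L^2(\F_U)$. By Lemma~\ref{lem:cond}, the map $Y\mapsto\E[Yf_\nu]$ is continuous from $L^2(\F_U)$ to $\mathcal B_\Delta$. Call $U$ \emph{good} if it is a disk, or a half-disk on whose diameter \eqref{eq:serre} holds. Theorem~\ref{thm:coul} gives
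\begin{equation}\label{eq:good}
\E[Yf_\nu]\ \text{is regular for every good $U$ and every }Y\in L^2(\F_U).
\end{equation}

Now fix $\bc$, a window, and an observable $|O|\le1$ that is away from the interior of the window. Put $F_\eps(z)=\E[O\,W_\eps(z)\T]$ and $\Lambda=\Lambda(\bc)$.

\begin{lemma}\label{lem:approx}
For each $U$ in the window there is a function $F^U$ on $\Omega\setminus\R$ such that, for $\eps\le d(z)/4$,
\[
\|F^U(z)\|\le C\Lambda\,d(z)^{-\Delta},\qquad \|F_\eps(z)-F^U(z)\|\le C\Lambda\big(\eps^{-\Delta}r^{\n/2}+d(z)^{-\Delta}\eps\big).
\]
If $U$ is good, then $F^U$ is regular.
\end{lemma}
\begin{proof}
Write $\T=\Theta_-\T_U\Theta_+$, where $\Theta_\pm$ are $\F_U$-measurable. Put
\[
Y=\exp\sum_i\big(b_iL_i(\R\setminus\Omega)-\mu_iA_i(\HH\setminus U)\big),\qquad D=e^{-\frac12\sum_i\mu_iA_i(\HH\setminus U)},\qquad \chi=\mathbf 1_{Y\le r^{-\n}D},
\]
so that $\|\Theta_-\|\|\Theta_+\|\le CY$. We define
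\[
F^U(z)=\sum_{|\nu|\le\n}\E\big[O\chi\,\Theta_-f_\nu(z)\Theta_+\big].
\]
It is regular for good $U$ by \eqref{eq:good}.

On $\{\mathsf m\le1\}$ we have $Y\le CZD$, as in \eqref{eq:Z}. Hence, on the whole probability space,
\begin{equation}\label{eq:Y}
\chi Y\le CD\,(Z+r^{-\n}\mathsf m^{2\n}).
\end{equation}
Let $T=\sum_{|\nu|\le\n}T_\nu$. On $\{\mathsf m\le1\}$ we have $\|\T_U-T\|\le C\mathsf m^{\n+1}$, and $\chi=0$ forces $CZ>r^{-\n}$. On $\{\mathsf m>1\}$ we use $\|\T\|\le CZD$ and $\|T\|\le C\mathsf m^{\n}$. In both cases
\begin{equation}\label{eq:rem}
\|\T-\chi\,\Theta_-T\Theta_+\|\le CD\big[(Z+r^{-\n}\mathsf m^{2\n})\,\mathsf m^{\n+1}+r^{\n/2}Z^{3/2}\big].
\end{equation}

The balls $E_0,E_1$ avoid $U$, so $\mathsf a^kD\le C_ke^{-\frac14\sum_i\mu_iA_i(E_1)}$ for every $k$. Apply H\"older's inequality with exponents $(\frac43,12,12,12)$, together with (H) and \eqref{eq:mom}. The difference \eqref{eq:rem} then contributes at most $C\Lambda\eps^{-\Delta}r^{\n/2}$ to $F_\eps$. The remaining term is $\sum_\nu\E[O\chi\,\Theta_-f_{\nu,\eps}\Theta_+]$, which is controlled by \eqref{eq:Y} and Lemma~\ref{lem:cond}.
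\end{proof}

\subsection{Proof of Theorem~\ref{thm:ward}}
We work at fixed $\bc$. All bounds are proportional to $\Lambda(\bc)$, so the conclusions can be integrated over $\bc$ by \eqref{eq:Lambda}.

\subsubsection{Existence}
Let $z\in\HH$ be at distance at least $\delta\in(0,1]$ from $\R$ and from the edge of the window. The lower half-plane is treated in the same way. Let $\eps\le(\delta/4)^{2\Delta}$, and apply Lemma~\ref{lem:approx} to the disk with center $z$ and radius $r=\eps^{1/(2\Delta)}$. Since $\n\ge4\Delta^2+2\Delta$, we get $\|F_\eps(z)-F_{\eps'}(z)\|\le C\Lambda\eps^{1/2}$ for $\eps'\in[\eps/2,\eps]$. Summing over dyadic scales, $F_\eps$ has a limit $F$, and
\begin{equation}\label{eq:rate}
\|F(z)-F_\eps(z)\|\le C\Lambda\,\eps^{1/2}\qquad\text{for }\eps\le(\delta/4)^{2\Delta}.
\end{equation}

\subsubsection{Holomorphy}
Let $U$ be good, with small radius $r$, and put $\delta=r^{2\Delta+2}$ and $\eps=(\delta/4)^{2\Delta}$. Let $\frac12\Omega$ be obtained from $\Omega$ by halving the radius. Our choice of $\n$ gives $\eps^{-\Delta}r^{\n/2}\le C\delta$. By \eqref{eq:rate} and Lemma~\ref{lem:approx},
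\begin{equation}\label{eq:close}
\|F(z)-F^U(z)\|\le C\Lambda\,\delta\qquad\text{for }z\in\tfrac12\Omega,\ |\im z|\ge\delta .
\end{equation}
By Lemma~\ref{lem:reg} and scaling, $\|F^U\|\le C\Lambda r^{-\Delta}$ and $\|\partial F^U\|\le C\Lambda r^{-\Delta-1}$ on $\frac12\Omega$.

Away from $\R$, the function $F$ is within $O(r^{2\Delta+2})$ of a holomorphic function on every disk of radius $r/2$. It is therefore continuous. Cutting a rectangle into $O(r^{-2})$ pieces of size $r/2$ shows that the integral of $F$ around it vanishes. By Morera's theorem, this proves (1).

Now let $x$ belong to an arc where \eqref{eq:serre} holds, and let $U$ be the half-disk centered at $x$. For $\delta\le|y|,|y'|\le2\delta$ we obtain
\[
\|F(x+\ii y)-F(x+\ii y')\|\le C\Lambda(\delta+\delta r^{-\Delta-1})\le C\Lambda\,\delta^{1/2}.
\]
Here $y$ and $y'$ may have opposite signs. So the limits of $F$ from above and from below exist, locally uniformly in $x$, and they coincide. Hence $F$ is continuous across the arc, and therefore holomorphic. This proves (2).

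Together with \eqref{eq:rate} at a fixed scale, the argument also gives $\|F\|\le C\Lambda$ at a fixed distance from the edge of the window.

\subsubsection{Poles}
Take $O=1$, and apply the last bound to the families of windows. In the original units it reads $\|F(z)\|\le C\Lambda\ell^{-\Delta}$ for $|z-z_k|=\ell\to0$, and also for $|z|=\ell\to\infty$. So $F$ is rational, it vanishes at infinity, and its poles have order at most $\Delta$.

It remains to find the leading coefficients. For fixed $\eps$, the variables $(\ii\ell)^\Delta W_{\eps\ell}(z_k+\ii\ell)$ are bounded in $L^2$ as $\ell\to0$. After a Girsanov shift by any $e^{X(\varphi)}$, their mean is $(\ii\ell)^\Delta W[-\frac{\alpha_k}2\log(\cdot-z_k)+\text{smooth}](z_k+\ii\ell)$, which tends to $w(\alpha_k)$. So they converge weakly in $L^2$ to the constant $w(\alpha_k)$.

Since $\T\in L^2$ and \eqref{eq:rate} is uniform in $\ell$, we get $(\ii\ell)^\Delta F(z_k+\ii\ell)\to w(\alpha_k)\E[\T]$. The points $\bar z_k$ are treated in the same way. This proves \eqref{eq:ward}.\qed

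\subsection{Proof of Theorem~\ref{thm:converse}}
Let $\Delta$ be the largest spin of the generators. Choose a half-disk $U$ centered on $I_l$, whose closure avoids the insertions. After a dilation, it lies inside the unit disk. Suppose that $\ps{W_j(z)\,O\,\V}$ extends holomorphically to $\Omega$ for all $j$ and all $O$ away from $\Omega$. We prove \eqref{eq:serre} by sending the constant mode to $-\infty$.

For $\tau\in(0,1]$ define $\bc_\tau$ by $e^{\frac\gamma2\ps{e_i,\bc_\tau}}=\tau$ for all $i$. Adding $\bc_\tau$ to the field multiplies $T_\nu$ by $\tau^{|\nu|}$. Let $g\in C_c(\mathfrak a)$. Let $Y$ be a bounded $\F_U$-measurable variable that vanishes unless all masses outside $U$, computed at $\bc=0$, are below some fixed level.

The $\Psi_l$ are invertible. So $\Theta_\pm^{-1}$ are bounded, uniformly in $\tau$, wherever $g(\bc-\bc_\tau)Y\ne0$. As observables, take $e^{-\ps{\mathbf s,\bc}}g(\bc-\bc_\tau)Y$ times products of entries of $\Theta_-^{-1}$ and $\Theta_+^{-1}$. It follows that
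\[
F_\tau(z)=\lim_{\eps\to0}\int g(\bc-\bc_\tau)\,\E\big[Y\,W_{j,\eps}(z)\,\T_U\big]\,d\bc
\]
extends holomorphically to $\Omega$.

Since $\Lambda\le1$, the rate \eqref{eq:rate} is uniform in $\tau$. On the support of $gY$ we have $\|\T_U\|\le CZ$. Replacing $\T_U$ by $\sum_{|\nu|\le\n}T_\nu$ therefore costs $O(\eps^{-\Delta}\tau^{\n+1})$. Take $\eps=\tau^{12}(d(z)/4)^{2\Delta}$, use Lemma~\ref{lem:cond}, and note that $\n\ge12\Delta+5$. We obtain
\[
F_\tau=\sum_{|\nu|\le5}\tau^{|\nu|}\Big(\int g(\bc)e^{\frac\gamma2\ps{\nu,\bc}}d\bc\Big)\E[Yf_\nu]+O(\tau^6)\qquad\text{in }\mathcal B_{2\Delta^2},
\]
where $f_\nu$ is computed at $\bc=0$.

By Lemma~\ref{lem:reg}, the coefficient of each power of $\tau$ is regular. Varying $g$, each $\E[Yf_\nu]$ with $|\nu|\le5$ is regular. The variables $Y$ that we allowed are dense in $L^2(\F_U)$, so the integrals in \eqref{eq:weak} are regular.

Letting $\varphi$ concentrate near real points $u\notin\overline\Omega$ adds arbitrary combinations of the functions $\log(\cdot-u)$ to $\psi$. As in Theorem~\ref{thm:coul}, these are dense modulo constants. Hence $\I^U_\nu[\pi_B,\psi]$ is regular for all $\psi$ and all $|\nu|\le5$. Since $m_{ij}+2\le5$, Propositions~\ref{prop:conv} and~\ref{prop:alg} give \eqref{eq:serre}.\qed

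\section{Implications on the correlation functions}

\subsection{Degenerate fields: proof of Theorem~\ref{thm:null}}
We repeat the argument with a half-disk $U$ centered at $s_l$, which we take as the origin. The insertion is a frozen point with letter $x_*$. By \eqref{eq:deg},
\[
\kappa_{i*}\le0,\qquad q_{i*}=(-1)^{n_i}e^{-\ii m_i\theta_i}.
\]
We set $\pi(\mathsf u\,x_*\mathsf v)=\pi_{B^{(l-1)}}(\mathsf u)\,\Psi_l\,\pi_{B^{(l)}}(\mathsf v)$, and $\T_U$ now contains $\Psi_l$.

Call a family $(f^a)$ in $\mathcal B_\Delta$ \emph{null} if each $f^a$ extends holomorphically to $\Omega\setminus\{0\}$ and $\sum_a\Res_0z^{k_a}f^a=0$. By Lemma~\ref{lem:reg}, null families form a closed subspace that is stable under integration.

\subsubsection{The algebra}
Put $S_{i*}=\prod_{n=0}^{m_i}(\mathsf L_i-q_{ii}^nq_{i*}\mathsf R_i)x_*$. Appendix~\ref{app} shows that Proposition~\ref{prop:alg} holds for $S_{i*}$, with
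\[
\Ch(S_{i*})=P_{i,m_i}(x_i,(-1)^{n_i}x_i)\cdot x_* .
\]
By \eqref{eq:serre} and \eqref{eq:fusion}, $\pi\circ\Ch$ vanishes on the ideal generated by the $S_{ij}$ and the $S_{i*}$, in degree one in $x_*$.

Statement (GK) holds for this ideal. To see this, normalize the Cartan datum $i\cdot j$ of $\g$ so that short roots have square $2$. Add a node with $*\cdot*=2$ and $*\cdot i=-\frac12m_i\,(i\cdot i)$. This is again a Cartan datum, and in degree one in $x_*$ its Serre ideal is ours when all $n_i$ are even. In general, multiply each word by $(-1)^{n_i}$ for every letter $x_i$ to the right of $x_*$. Up to overall signs, this reduces both the elements $S_{i*}$ and the forms $\partial_{j_1}\cdots\partial_{j_p}$ to the even case.

\subsubsection{The Coulomb gas integrals}
Take a confining background whose other frozen points are far away. By \eqref{eq:split} and Theorem~\ref{thm:coul} for disks, $\I^\HH_\nu$ is holomorphic off $\R$. Proposition~\ref{prop:chord} identifies it with $\J_\nu$ near $(\Omega\cap\R)\setminus\{0\}$, hence on all of $\Omega\setminus\R$.

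By (GK) and Lemma~\ref{lem:cont}, $\J_\nu$ is a combination of contour integrals in which $x_*$ is the group of angle $0$ and every other point of $I$ has its own arc. By \eqref{eq:screen} the arcs can be moved across $z$. So a single such expression represents $\J_\nu$ on a neighborhood of $\Omega\cap\R$ with $0$ removed, and all its arcs avoid that neighborhood.

In this expression the current appears only through $W^a[\tilde\psi-\frac{\beta_l}2\log](z)$, where $\tilde\psi$ is holomorphic at $0$. By \eqref{eq:null}, the family of the $\J_\nu$ is null. The induction and density arguments of Theorem~\ref{thm:coul}, and the passage to \eqref{eq:good}, only use the fact that regular functions form a closed subspace stable under integration. They therefore show that the families $\E[Yf_\nu]$ are null.

\subsubsection{The correlation functions}
Since $\ps{\beta_l,e_i}\le0$, the insertion multiplies the chaos measures by bounded densities. Its contribution to the field has bounded oscillation on each $B(z,\frac34d(z))$. So \eqref{eq:mom}, Lemmas~\ref{lem:cond} and~\ref{lem:approx}, and \eqref{eq:close} hold in a window that contains $s_l$. The approximating family $(F^{U,a})$ is null.

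We compute $\sum_a\Res_0z^{k_a}F^a$ by integrating $\sum_az^{k_a}(F^a-F^{U,a})$ over $|z|=r/4$. Where $|\im z|\ge\delta$ we use \eqref{eq:close}. The rest of the circle has length $O(\delta)$, and there both functions are $O(r^{-\Delta})$, by Theorem~\ref{thm:ward} and Lemma~\ref{lem:reg}. Since $k_a\ge-\Delta$, the total is $O(\delta r^{-2\Delta})=O(r^2)$. Letting $r\to0$ and integrating over $\bc$ proves the theorem.\qed

\subsection{Scalar boundary conditions}
For odd $k$ put
\[
b_{i,k}=\sqrt{\frac{\mu_i}{\sin\theta_i}}\,\cos\frac{k\theta_i}2 .
\]
We call $B_i$ \emph{critical} if $B_i=\pm b_{i,1}$, that is, if $B_i^2=\frac{\mu_i}2\cot\frac{\theta_i}2$.

\begin{corollary}\label{cor:scalar}
Let $\rk\ge2$, let $\gamma<\gamma_0(\g)$, and assume \textup{(H)}. Scalars $B_i$ preserve $\mathcal W(\g)$, in the sense of Theorem~\ref{thm:ward}(2) for the generators, exactly in the following cases:
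\begin{enumerate}
\item in every type, when all $B_i$ vanish or all are critical;
\item in type $B_\rk$, when the long roots are critical and the short root is arbitrary;
\item in type $C_\rk$, when the short roots have $B_i=0$ and the long root is arbitrary;
\item in type $F_4$, when the long roots are critical and the short roots have $B_i=0$;
\item in type $G_2$, when the long root is critical and the short root has $B_i=\pm b_{i,3}$.
\end{enumerate}
\end{corollary}
\begin{proof}
The polynomial $P_{i,m}(x,x)$ vanishes identically for even $m$. For odd $m$ its roots are the $\pm b_{i,k}$ with $k\le m$ odd. So \eqref{eq:serre} says that $B_i$ is one of these roots whenever $m_{ij}$ is odd and $B_j\ne0$. The list follows by inspecting the Dynkin diagrams.
\end{proof}

The same pattern, including the second value in type $G_2$, appears in the algebraic analysis of the affine models in \cite{BB}.

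Both hypotheses (H) and \eqref{eq:fusion} of Theorem~\ref{thm:null} can be met in every type. If $B_i=b_{i,1}$ on both sides, then \eqref{eq:fusion} holds for all $m_i$ and all even $n_i$. If $B_i=0$ on both sides, it holds for all even $m_i$ and all $n_i$.

\subsection{Matrix boundary conditions}
Let $\g$ be simply laced. Choose Hermitian involutions $\Gamma_i$ that anticommute for adjacent nodes and commute otherwise, for example tensor products of Pauli matrices. Then
\[
B_i=\sqrt{\tfrac{\mu_i}2\tan\tfrac{\theta_i}2}\ \Gamma_i
\]
satisfy \eqref{eq:serre}. The bound on $b_i$ in Lemma~\ref{lem:int}(2) becomes $4\rk\sin^2(\theta_i/2)<1$, which holds for small $\gamma$. So Theorem~\ref{thm:ward} applies to these non-commuting boundary conditions.

For any $\g$, a finite-dimensional $\g$-module deforms to a $U_q(\g)$-module for $q$ near $1$. By \cite{Let,Kolb}, the operators
\[
B_i=\sqrt{\mu_i\sin\theta_i}\,\big(F_i+q_i^{-1}E_iK_i^{-1}\big),\qquad q_i=e^{\ii\theta_i},
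\]
satisfy \eqref{eq:serre}. Their norms are $O(\gamma\sqrt{\mu_i})$, so Lemma~\ref{lem:int}(2) applies once $\gamma$ is small enough in terms of the module. Every finite-dimensional $\g$-module therefore defines, at small coupling, a boundary Toda theory with $W$-symmetry.

\appendix
\section{Evaluation of some chord sums}\label{app}
We prove Proposition~\ref{prop:alg} and its version for $S_{i*}$. Related computations appear in \cite{CKY}, and factorized relations such as \eqref{eq:P} appear in \cite{BV}.

Let $\partial_i'$ be the mirror image of $\partial_i$, which acts from the right. In a chord diagram, the first letter is either unpaired or joined to a later letter. In the second case we may charge its chord one factor $q$ for each letter that it encloses, and then delete it. This gives $q$ for a crossing and $q^2$ for a nesting, as required. The same applies to the last letter. Hence, with $\zeta_k=0$ for frozen letters,
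\begin{equation}\label{eq:rec}
\Ch(x_k\mathsf w)=x_k\Ch(\mathsf w)+\zeta_k\Ch(\partial_k\mathsf w),\qquad \Ch(\mathsf wx_k)=\Ch(\mathsf w)x_k+\zeta_k\Ch(\partial_k'\mathsf w).
\end{equation}

Fix $i$, and let $j\neq i$ be a color or the letter $*$. Write $p=q_{ii}=e^{2\ii\theta_i}$ and $\varrho=q_{ij}=\epsilon\,e^{-\ii m\theta_i}$, where $\epsilon=\pm1$. Then $\varrho^2=p^{-m}$. Define
\[
y_0=x_j,\qquad y_{n+1}=x_iy_n-p^n\varrho\,y_nx_i,
\]
so that $y_{m+1}=S_{ij}$. Induction on $n\ge1$ gives
\[
\partial_iy_n=\frac{1-p^n}{1-p}(1-p^{n-1}\varrho^2)\,y_{n-1},\qquad \partial_i'y_n=\partial_jy_n=0,\qquad \partial_j'y_n=\prod_{k=0}^{n-1}(1-p^k\varrho^2)\,x_i^n .
\]
Thus every $\partial_k$ and $\partial_k'$ kills $S_{ij}$. Removing the letters of $\mathsf u$ and $\mathsf v$ one at a time with \eqref{eq:rec} proves the second assertion of the proposition.

For the first assertion, write $\Ch(y_n)=f_n(\mathsf L_i,\mathsf R_i)x_j$. Put $c=\zeta_i/(p-1)=\mu_i/(4\sin\theta_i)$. By \eqref{eq:rec},
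\[
f_{n+1}(x,y)=(x-p^n\varrho y)f_n-c\,(1-p^n)(1-p^{n-1}\varrho^2)f_{n-1},\qquad f_0=1 .
\]
Set $x=2\sqrt c\cos\phi$, $y=2\sqrt c\cos\phi'$ and $a=\varrho e^{\ii\phi'}$. This is then the recurrence of the Al-Salam--Chihara polynomials with parameters $a$ and $\varrho^2/a$. Their explicit form \cite[\S14.8]{KLS} gives
\[
f_n=c^{n/2}a^{-n}\sum_{k=0}^n\frac{(p^{-n};p)_k\,(ae^{\ii\phi};p)_k\,(ae^{-\ii\phi};p)_k}{(p;p)_k}\,(\varrho^2p^k;p)_{n-k}\,p^k .
\]
For $n=m+1$, the factor $(p^{k-m};p)_{m+1-k}$ vanishes unless $k=m+1$. So $f_{m+1}$ is the monic polynomial in $x$ whose roots are
\[
2\epsilon\sqrt c\cos(\phi'+k\theta_i),\qquad k=-m,-m+2,\dots,m.
\]
The roots with indices $\pm k$ give the factor $x^2+y^2-2\epsilon xy\cos k\theta_i-4c\sin^2k\theta_i$. The root with $k=0$ gives $x-\epsilon y$. Hence $f_{m+1}(x,y)=P_{i,m}(x,\epsilon y)$.\qed

\end{document}
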